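# Exact efficiency bounds for differentially private inference

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact asymptotic cost of Gaussian differential privacy in testing and in regular parametric estimation. The main tool comes from robust Approximate Bayesian Computation (ABC): a bounded estimating function, fixed at a preliminary estimate and blurred by a Gaussian kernel. For any two simple hypotheses and any sample size, we find the power of the best private test, with an error of the order of the privacy parameter. For any regular model, we find the local asymptotic minimax constant and an estimator that attains it. The constant is computed for the multivariate normal mean.

## 1 Introduction

Differential privacy (Dwork et al., 2006) is a standard requirement for statistics released from confidential records, in official surveys, medicine and industry. It limits the effect of any single record on the distribution of the output. Without this requirement, the Neyman–Pearson lemma gives the best power of a test, and the Hájek–Le Cam theorem gives the best asymptotic risk of an estimator. It is natural to ask what replaces these two results when the output must be private.

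The question has been studied from several sides. Smith (2011) shows that the Fisher bound remains attainable when the privacy requirement is mild relative to the sample size, and Chen et al. (2026) give related results for tests. Private $M$-estimation is developed by Chaudhuri and Hsu (2012), Avella-Medina (2021) and Avella-Medina et al. (2023). Canonne et al. (2019) characterise the sample size needed to test two simple hypotheses under pure privacy, and McMillan et al. (2022) derive local minimax rates for a real parameter. Cai et al. (2021, 2023) obtain minimax rates through a lower bound based on the score, while Nikolov and Tang (2024) study the optimality of Gaussian noise among unbiased releases of a mean. Exact results are available for tests on binary data (Awan and Vadhan, 2023) and for the local model, in which every record is randomised separately (Steinberger, 2024).

These results leave a gap. When privacy has a first-order cost, the general upper and lower bounds differ by constant or logarithmic factors. They therefore cannot tell whether a given procedure wastes half of the sample. To our knowledge, the optimal constant has not been determined in this regime, even for the mean of a univariate normal distribution.

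Here we close the gap for Gaussian differential privacy (Dong et al., 2022) and, under quadratic loss, for concentrated privacy (Bun and Steinke, 2016). We start from an idea of Ruli, Sartori and Ventura (2017). Their ABC method summarises a sample by a rescaled bounded estimating function, evaluated at a fixed estimate. Observed and simulated summaries are compared through a Gaussian kernel, and the consistency correction cancels in the comparison. If the kernel is read as noise that is actually added, this summary is a private release. We show that no other private procedure does better to first order. The reason is that every private procedure contains a summary of this kind: its linear projection supplies the estimating function, and its internal randomness supplies the kernel.

Section 2 fixes the notation. Section 3 gives the optimal test, the optimal estimator and the matching lower bounds. Section 4 treats the normal mean, and Section 5 discusses what remains open.

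## 2 Background on private releases and estimating functions

Let $y=(y_1,\dots,y_n)\in\mathcal Y^n$, and let $y^{i,x}$ be the sample with $y_i$ replaced by $x$. Two samples are neighbours if they differ in at most one entry. A release is a Markov kernel $y\mapsto M_y$. Write $\Phi$ and $\phi$ for the standard normal distribution function and density. A release is $\mu$-Gaussian differentially private ($\mu$-GDP) if, for all neighbours $y,y'$ and all events $A$,

$$M_y(A)\le \Phi\{\Phi^{-1}(M_{y'}(A))+\mu\}. \tag{1}$$

We use three standard facts (Dong et al., 2022; Bun and Steinke, 2016). First, (1) is preserved by randomised post-processing. Second, the release $u(y)+N(0,\Lambda)$ is $\mu$-GDP if $\{u(y)-u(y')\}\{u(y)-u(y')\}^T\preceq\mu^2\Lambda$ for all neighbours. Third, (1) implies that, for all neighbours,

$$\chi^2(M_y\,\|\,M_{y'})\le\kappa^2,\qquad \kappa^2=e^{\mu^2}-1. \tag{2}$$

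Condition (2) is also preserved by post-processing. It holds under $(\mu^2/2)$-zero-concentrated privacy and under pure $\mu$-differential privacy as well.

We also need the Berry–Esseen theorem in the following form.

**(BE)** Let $V$ have unit variance and be the sum of a centred normal variable and of centred variables bounded by $b$, all independent. Then the Kolmogorov and Wasserstein-1 distances between $V$ and $N(0,1)$ are at most $Cb$, with $C$ absolute.

This follows from the usual bounds in terms of third moments (Chen et al., 2011, Chap. 3), after splitting the normal term into many small independent pieces.

For estimation, let $\{P_\theta:\theta\in\Theta\}$ be an identifiable model with densities $p_\theta$, where $\Theta\subseteq\mathbb R^d$ is open. We assume that it is regular. That is, $\theta\mapsto p_\theta^{1/2}$ is continuously differentiable in $L^2$, with derivative $\frac12 s_\theta p_\theta^{1/2}$, and the Fisher information $I(\theta)=E_\theta(s_\theta s_\theta^T)$ is nonsingular. Then $\theta\mapsto p_\theta$ is continuously differentiable in $L^1$. The target is a continuously differentiable function $\gamma:\Theta\to\mathbb R^k$ with Jacobian $\Gamma(\theta)\ne0$. We write $|\cdot|$ for the Euclidean and Frobenius norms.

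For a bounded measurable $\psi:\mathcal Y\to\mathbb R^k$, the sensitivity and variability matrices are

$$H_\theta(\psi)=E_\theta(\psi s_\theta^T)=\partial E_\theta\psi/\partial\theta^T,\qquad J_\theta(\psi)=\operatorname{var}_\theta\psi .$$

Put $\operatorname{osc}\psi=\sup_{x,x'}|\psi(x)-\psi(x')|$. We say that $\Sigma$ *encloses* $\psi$ if $\{\psi(x)-\psi(x')\}\{\psi(x)-\psi(x')\}^T\preceq\Sigma$ for all $x,x'$, and we define

$$S(\psi)^2=\min\{\operatorname{tr}\Sigma:\ \Sigma\text{ encloses }\psi\}.$$

The functional $S$ is a seminorm, because $(a+b)(a+b)^T\preceq aa^T/t+bb^T/(1-t)$ for $0<t<1$. Moreover, $\operatorname{osc}\psi\le S(\psi)\le k^{1/2}\operatorname{osc}\psi$ and $\operatorname{tr}J_\theta(\psi)\le S(\psi)^2$. By continuity in $L^1$ of $p_\theta$ and of its derivative, for $\theta,\theta'$ in a compact set,

$$|H_\theta(\psi)-H_{\theta'}(\psi)|\le\omega S(\psi),\qquad |\operatorname{tr}J_\theta(\psi)-\operatorname{tr}J_{\theta'}(\psi)|\le\omega S(\psi)^2, \tag{3}$$

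where $\omega$ does not depend on $\psi$ and tends to zero with $|\theta-\theta'|$.

## 3 Efficient private inference

Suppose that $\Sigma=BB^T$ is nonsingular and encloses $\psi$, and fix a value $\tilde\theta$. Then

$$B^{-1}\sum_{i=1}^n\{\psi(y_i)-E_{\tilde\theta}\psi\}+N(0,\mu^{-2}\,\mathrm{Id}) \tag{4}$$

is $\mu$-GDP. This is the summary of Ruli et al. (2017), with two changes. The scaling comes from an enclosing matrix instead of the variability matrix, and the bandwidth is fixed by $\mu$ instead of tending to zero. The optimal procedures below are built from releases of this form.

### 3.1 Tests

Let $P$ and $Q$ be arbitrary distributions on $\mathcal Y$, and write $P\psi=\int\psi\,dP$. Let $\beta_n(\alpha)$ be the supremum of the power against $Q^n$ over all $\mu$-GDP tests of $P^n$ with level at most $\alpha$. For $P_t=(1-t)P+tQ$ and bounded real $\psi$, define

$$|\psi|_t^2=n\operatorname{var}_{P_t}\psi+\frac{(\operatorname{osc}\psi)^2}{\mu^2},\qquad D=D_n(P,Q)=\sup_{|\psi|_0\le1}n(Q-P)\psi .$$

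Note that $0\le D\le n\mu$.

The supremum is a two-dimensional problem. Optimising over shifts and multiples of $\psi$ gives

$$D^2=\sup_\psi\left\{2n(Q-P)\psi-nP\psi^2-(\operatorname{osc}\psi)^2/\mu^2\right\}. \tag{5}$$

Among functions with values in $[l,u]$, the first two terms are maximised pointwise by $dQ/dP-1$ censored to $[l,u]$. Hence only censored likelihood ratios need be considered, as in Huber (1965).

**Lemma 3.1.** *For every bounded $\psi$ and $t\in[0,1]$, we have $\big||\psi|_t^2-|\psi|_0^2\big|\le2\mu D|\psi|_0^2$.*

**Proof.** We may assume that $|\psi|_0=1$ and $P\psi=0$, so that $\sup|\psi|\le\operatorname{osc}\psi\le\mu$. Then $\operatorname{osc}(\psi^2)\le\mu\operatorname{osc}\psi$ and $\operatorname{var}_P(\psi^2)\le\mu^2\operatorname{var}_P\psi$. Thus $|\psi^2|_0\le\mu$, and the definition of $D$ gives $n|(Q-P)\psi^2|\le\mu D$. Also $n(Q\psi)^2\le\mu n|Q\psi|\le\mu D$. The claim follows from

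$$\operatorname{var}_{P_t}\psi-\operatorname{var}_P\psi=t(Q-P)\psi^2-t^2(Q\psi)^2.\qquad\square$$

Theorem 3.1 below is a private counterpart of the Neyman–Pearson lemma. It requires no regularity conditions.

**Theorem 3.1.** *For each $\alpha\in(0,1)$ there is a constant $C_\alpha$, depending only on $\alpha$, such that for all $\mathcal Y$, $P$, $Q$, $n$ and $\mu$,*

$$\left|\beta_n(\alpha)-\Phi\{\Phi^{-1}(\alpha)+D_n(P,Q)\}\right|\le C_\alpha\mu .$$

*This accuracy is attained by thresholding a sum of censored likelihood ratios with Gaussian noise added.*

**Proof.** Put $z_\alpha=\Phi^{-1}(\alpha)$. By enlarging $C_\alpha$, we may assume that $\mu$ is smaller than a constant depending on $\alpha$.

*Upper bound.* If $\mu D>1/4$, then $1-\Phi(z_\alpha+D)\le C_\alpha\mu$ and there is nothing to prove. Assume that $\mu D\le1/4$. By Lemma 3.1, for all $\psi$ and $t$,

$$n(Q-P)\psi\le D'|\psi|_t,\qquad D'=D(1-2\mu D)^{-1/2}\le D+2\mu D^2. \tag{6}$$

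Let $g(y)$ be the rejection probability of a $\mu$-GDP test of level at most $\alpha$. If $g$ equals 0 or 1 somewhere, it is constant by (1), and the bound is trivial. Otherwise $f=\Phi^{-1}(g)$ is finite and changes by at most $\mu$ between neighbours.

Fix $t$, let $Y\sim P_t^n$, and put

$$\beta(t)=Eg(Y),\qquad \psi_t(x)=\sum_{i=1}^n\{Eg(Y^{i,x})-\beta(t)\}.$$

Then $P_t\psi_t=0$, $\beta'(t)=(Q-P)\psi_t$ and $\sum_iE\{g(Y)\psi_t(Y_i)\}=P_t\psi_t^2$. The values $f(Y)$, $f(Y^{i,x})$ and $f(Y^{i,x'})$ are within $\mu$ of each other, and $|\phi'|\le1/4$. The mean value theorem therefore gives

$$\operatorname{osc}\psi_t\le n\mu w,\qquad w=E\phi\{f(Y)\}+\mu/4. \tag{7}$$

Let $\xi\sim N(0,1)$ be independent of $Y$, and define

$$A=\{\xi\le f(Y)\},\qquad U=\frac1n\sum_{i=1}^n\psi_t(Y_i)-w\xi,\qquad \sigma^2=\operatorname{var}U=\frac{P_t\psi_t^2}{n}+w^2 .$$

The event $A$ has probability $\beta(t)$, and $E(-\xi1_A)=E\phi\{f(Y)\}$. Hence

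$$E(U1_A)=\sigma^2-w\mu/4\ge\sigma^2-\sigma\mu/4 .$$

By (7), the summands $\psi_t(Y_i)/(n\sigma)$ of $U/\sigma$ are bounded by $\mu$. Write $G(u)=\phi\{\Phi^{-1}(u)\}$ and $z=\Phi^{-1}\{1-\beta(t)\}$. The Wasserstein bound in (BE) yields

$$E(U1_A)/\sigma\le E(U/\sigma-z)_++z\beta(t)\le E(\xi-z)_++z\beta(t)+C\mu=G\{\beta(t)\}+C\mu .$$

It follows that $\sigma\le G\{\beta(t)\}+C\mu$. By (7) we also have $|\psi_t|_t\le n\sigma$, so (6) gives

$$\beta'(t)\le D'\left[G\{\beta(t)\}+C\mu\right]. \tag{8}$$

To integrate (8), put $x_t=z_\alpha+D't$ and $e(t)=\beta(t)-\Phi(x_t)$. The function $G$ is concave, with $G'\{\Phi(x)\}=-x$. Hence $e'(t)\le D'\{-x_te(t)+C\mu\}$, that is,

$$\{e(t)/\phi(x_t)\}'\le C\mu D'/\phi(x_t).$$

Since $e(0)\le0$,

$$e(1)\le C\mu\,\phi(x_1)\int_{z_\alpha}^{x_1}\frac{dx}{\phi(x)}\le C_\alpha\mu .$$

In the last step we used $\int_0^a e^{(x^2-a^2)/2}dx\le2$ for $a\ge0$. Finally, by (6),

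$$\Phi(z_\alpha+D')-\Phi(z_\alpha+D)\le2\mu D^2\sup_{x\ge D}\phi(z_\alpha+x)\le C_\alpha\mu .$$

*Attainment.* The case $D=0$ is trivial. Otherwise, by (5), choose an affine function $\psi$ of a censored likelihood ratio with $P\psi=0$, $|\psi|_0=1$ and $D-\mu\le nQ\psi\le D$. The statistic

$$V=\sum_i\psi(y_i)+(\operatorname{osc}\psi/\mu)\,\xi$$

is $\mu$-GDP, and its centred summands are bounded by $\mu$. Under $P^n$ it has mean 0 and variance 1. By (BE), its upper $\alpha$-quantile $c$ satisfies $|c+z_\alpha|\le C_\alpha\mu$. Under $Q^n$ it has mean $nQ\psi$ and variance $\tau^2=|\psi|_1^2$, where $|\tau^2-1|\le2\mu D$ by Lemma 3.1.

If $\mu D\le1/4$, then by (BE) the test $\{V>c\}$ has power at least

$$\Phi\{(z_\alpha+D)/\tau\}-C_\alpha\mu\ge\Phi(z_\alpha+D)-C'_\alpha\mu .$$

The second inequality holds because $D|z_\alpha+D|\,\phi\{(z_\alpha+D)/2\}$ is bounded in $D$. If $\mu D>1/4$, then $nQ\psi-c\ge D/2$. Chebyshev's inequality bounds the probability of acceptance by $4(1+2\mu D)/D^2\le96\mu^2$. $\square$

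The theorem gives the optimal sample size with its constant. Treating $n$ as real, we have $t^{1/2}D_n\le D_{tn}\le tD_n$ for $t\ge1$. For $P\neq Q$ and $\alpha<\beta<1$, let $n_0$ solve $D_{n_0}=\Phi^{-1}(\beta)-\Phi^{-1}(\alpha)$, and note that $n_0\ge D_{n_0}/\mu$. The smallest sample size giving level $\alpha$ and power $\beta$ is then $\{1+O(\mu)\}n_0$ as $\mu\to0$, uniformly in $P$ and $Q$.

The order $\mu$ of the error cannot be improved. If $P=\delta_0$ and $Q$ is Bernoulli with mean $\pi$, then $D=n\mu\pi$. Moreover, (1) gives $\beta_n(\alpha)=E\Phi(z_\alpha+\mu X)$, with $X\sim\mathrm{Bin}(n,\pi)$. For fixed $D$ and $n\to\infty$, the error tends to $\frac12\mu D\phi'(z_\alpha+D)+O(\mu^2)$.

### 3.2 Point estimation

Let $\mu=\mu_n$ be any sequence with $n\mu_n\to\infty$. This condition is necessary for consistency, since by (1) any two samples give outputs that are no easier to distinguish than $N(0,1)$ and $N(n\mu,1)$. Define the *private efficiency bound*

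$$R_n(\theta)=\inf\left\{\frac{\operatorname{tr}J_\theta(\psi)}{n}+\frac{S(\psi)^2}{n^2\mu_n^2}\ :\ \psi\text{ bounded},\ H_\theta(\psi)=\Gamma(\theta)\right\}. \tag{9}$$

This is a penalised version of Hampel's problem of optimal B-robust estimation (Hampel et al., 1986; Rieder, 1994). To separate the rate from the constant, put

$$r_n=\frac1n+\frac1{n^2\mu_n^2},\qquad \lambda_n=\frac1{1+n\mu_n^2},\qquad \|\psi\|_{\theta,\lambda}^2=(1-\lambda)\operatorname{tr}J_\theta(\psi)+\lambda S(\psi)^2 .$$

Then $R_n(\theta)=r_nv(\theta,\lambda_n)$, where $v(\theta,\lambda)=\inf\{\|\psi\|^2_{\theta,\lambda}:H_\theta(\psi)=\Gamma(\theta)\}$. From now on, constants may depend on the model, on $\gamma$ and on a compact set $\Theta_0\subset\Theta$.

**Lemma 3.2.** *For $\theta\in\Theta_0$, $\lambda\in[0,1]$ and every bounded $\psi$,*

$$v(\theta,\lambda)^{1/2}\le\|\psi\|_{\theta,\lambda}+C|H_\theta(\psi)-\Gamma(\theta)|. \tag{10}$$

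*Moreover, $v$ is continuous on $\Theta\times[0,1]$, and $v(\theta,\lambda)\ge v(\theta,0)=\operatorname{tr}\{\Gamma(\theta)I(\theta)^{-1}\Gamma(\theta)^T\}>0$.*

**Proof.** Truncating the coordinates of $s_\theta$ at a high level gives a bounded function whose sensitivity matrix is nonsingular at $\theta$, and hence near $\theta$. By compactness, there are functions $\zeta_\theta$, bounded uniformly over $\theta\in\Theta_0$, with $H_\theta(\zeta_\theta)=\mathrm{Id}$. The function $\psi+\{\Gamma(\theta)-H_\theta(\psi)\}\zeta_\theta$ satisfies the constraint, and the triangle inequality gives (10).

The Cauchy–Schwarz inequality gives

$$\|\psi\|^2_{\theta,\lambda}\ge\operatorname{tr}J_\theta(\psi)\ge\operatorname{tr}\{H_\theta(\psi)I(\theta)^{-1}H_\theta(\psi)^T\}. \tag{11}$$

This proves the lower bound on $v$. Equality at $\lambda=0$ follows by applying (10) to truncations of $\Gamma(\theta)I(\theta)^{-1}s_\theta$.

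Upper semicontinuity at $(\theta_0,\lambda_0)$ follows from (3) and (10), applied to a fixed near-minimiser at that point. If $\lambda_0>0$, near-minimisers at nearby points have bounded $S(\psi)$, so (3) and (10) also give lower semicontinuity. If $\lambda_0=0$, lower semicontinuity follows from $v(\theta,\lambda)\ge v(\theta,0)$ and the continuity of $I$ and $\Gamma$. $\square$

The estimator is given by Algorithm 1. It uses two ingredients, both constructed in the Appendix.

**(A1)** A bounded vector function $\zeta$ and a constant $c>0$ such that $|E_\theta\zeta-E_{\theta'}\zeta|\ge c|\theta-\theta'|$ on $\Theta_0$.

**(A2)** For a given $\varepsilon\in(0,1/2)$, finitely many bounded functions $\psi_j$, a number $\delta>0$ and a measurable rule $j(\tilde\theta,\lambda)$ on $\Theta_0\times[0,1]$. If $j=j(\tilde\theta,\lambda)$ and $|\theta-\tilde\theta|<\delta$, then $\theta\in\Theta$ and

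$$\|\psi_j\|_{\theta,\lambda}^2\le(1+\varepsilon)v(\theta,\lambda),\qquad |H_\theta(\psi_j)-\Gamma(\theta)|\le\varepsilon^2 .$$

Let $\Sigma_j$ enclose $\psi_j$, with $\operatorname{tr}\Sigma_j=S(\psi_j)^2$.

> **Algorithm 1** (private estimation with a fixed estimating function). Set $n_1=\lceil\varepsilon n\rceil$ and $n_2=n-n_1$.
>
> 1. Draw $Z_1=n_1^{-1}\sum_{i\le n_1}\zeta(y_i)+N\{0,(\operatorname{osc}\zeta)^2(n_1\mu)^{-2}\mathrm{Id}\}$.
> 2. Let $\tilde\theta$ be a measurable minimiser of $|Z_1-E_\theta\zeta|$ over $\Theta_0$, and set $j=j(\tilde\theta,\lambda_n)$.
> 3. Draw $Z_2=n_2^{-1}\sum_{i>n_1}\psi_j(y_i)+N\{0,(n_2\mu)^{-2}\Sigma_j\}$.
> 4. Simulate $y_1^*,\dots,y^*_{n^2}$ independently from $P_{\tilde\theta}$.
> 5. Return $T=\gamma(\tilde\theta)+Z_2-n^{-2}\sum_l\psi_j(y_l^*)$.

Step 5 takes the difference between an observed and a simulated summary. As in Ruli et al. (2017), this cancels the consistency correction. Here it means that $\psi_j$ can be censored as heavily as privacy requires, without creating a bias. Simulation has also been used to remove the bias of a given private release by Wang et al. (2025).

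**Theorem 3.2.** *Algorithm 1 is $\mu_n$-GDP. If $\varepsilon=\varepsilon_n\to0$ sufficiently slowly, its output $T_n$ satisfies*

$$\limsup_{n\to\infty}\ \sup_{\theta\in\Theta_0}\frac{E_\theta|T_n-\gamma(\theta)|^2}{R_n(\theta)}\le1 .$$

*If $k=1$, then $\{T_n-\gamma(\theta)\}/R_n(\theta)^{1/2}$ converges in distribution to $N(0,1)$, uniformly over $\Theta_0$.*

**Proof.** If two neighbours differ in the first block, then $Z_1$ is $\mu$-GDP and the remaining steps are post-processing. If they differ in the second block, then $Z_1$ has the same law under both, and $Z_2$ satisfies (1) conditionally on $Z_1$. The right-hand side of (1) is concave in $M_{y'}(A)$, so Jensen's inequality gives (1) for $(Z_1,Z_2)$, and hence for $T$.

Fix $\varepsilon$. Below, $C$ does not depend on $\varepsilon$, and all bounds are uniform over $\Theta_0$. By (A1), $|\tilde\theta-\theta|\le(2/c)|Z_1-E_\theta\zeta|$, so

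$$E_\theta|\tilde\theta-\theta|^4\le Cr_n^2/\varepsilon^4 .$$

Write $T-\gamma(\theta)=L+\rho_1+\rho_2$, where

$$L=Z_2-E_\theta\psi_j,\qquad \rho_1=\gamma(\tilde\theta)-\gamma(\theta)-(E_{\tilde\theta}\psi_j-E_\theta\psi_j),$$

and $\rho_2$ is the simulation error. We have $E|\rho_2|^2=O(n^{-2})$.

The event $|\tilde\theta-\theta|\ge\delta$ has probability $O(r_n^2)$. All three terms have bounded second moments given $Z_1$, so this event contributes $o(r_n)$ to the risk. On its complement, integrating $\Gamma-H(\psi_j)$ along the segment from $\theta$ to $\tilde\theta$ gives $|\rho_1|\le\varepsilon^2|\tilde\theta-\theta|$. The contribution of $\rho_1$ to the root mean squared error is thus at most $C\varepsilon r_n^{1/2}$.

Given $Z_1$, the term $L$ is centred, with

$$E(|L|^2\mid Z_1)=\frac{\operatorname{tr}J_\theta(\psi_j)}{n_2}+\frac{S(\psi_j)^2}{n_2^2\mu^2}.$$

This lies between $r_n\|\psi_j\|^2_{\theta,\lambda_n}$ and $(n/n_2)^2r_n\|\psi_j\|^2_{\theta,\lambda_n}$. When $|\tilde\theta-\theta|<\delta$ and $n$ is large, (A2) and (10) show that it differs from $R_n(\theta)$ by at most $C\varepsilon R_n(\theta)$. The upper limit in the statement is therefore at most $1+C\varepsilon$.

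If $k=1$, apply (BE) to $L$ given $Z_1$, on the same event. The summands are $O(1/n)$, while the standard deviation is at least of order $n^{-1/2}$. The Wasserstein distance between the standardised error and $N(0,1)$ is therefore at most $C\varepsilon+o(1)$. A diagonal choice of $\varepsilon_n$ completes the proof. $\square$

We now show that no estimator does better. The next lemma extracts an estimating function and a kernel from an arbitrary private estimator. It combines Hájek's projection with the Hammersley–Chapman–Robbins inequality, which was applied to private releases by Nikolov and Tang (2024).

**Lemma 3.3.** *Let $T$ satisfy (2) and take values in a ball of radius $b$ in $\mathbb R^k$. Put $m(y)=E(T\mid y)$, $W(y)=\operatorname{var}(T\mid y)$ and*

$$\psi_\theta(x)=\sum_{i=1}^n\{E_\theta m(Y^{i,x})-E_\theta m(Y)\},\qquad \Sigma_\theta=n^2\kappa^2\{E_\theta W(Y)+2\kappa b^2\,\mathrm{Id}\}.$$

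*Then $\Sigma_\theta$ encloses $\psi_\theta$, and*

$$\frac{\partial E_\theta T}{\partial\theta^T}=H_\theta(\psi_\theta),\qquad \operatorname{var}_\theta T\succeq\frac{J_\theta(\psi_\theta)}n+E_\theta W(Y). \tag{12}$$

**Proof.** Differentiating the product density gives the first part of (12). Let $m_i(Y_i)$ be the centred conditional expectation of $m(Y)$ given $Y_i$, so that $\psi_\theta=\sum_im_i$. Orthogonality and convexity give

$$\operatorname{var}_\theta m(Y)\succeq\sum_i\operatorname{var}_\theta m_i\succeq J_\theta(\psi_\theta)/n .$$

The second part of (12) follows from the law of total variance.

Let $u$ be a unit vector and let $y,y'$ be neighbours. By (2) and the Cauchy–Schwarz inequality,

$$|u^T\{m(y)-m(y')\}|\le\kappa\{u^TW(y')u\}^{1/2}.$$

The total variation distance between $M_y$ and $M_{y'}$ is at most $\kappa/2$, and $[u^T\{T-m(y)\}]^2$ takes values in $[0,4b^2]$. Hence

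$$u^TW(y')u\le u^TW(y)u+2\kappa b^2 .$$

Apply the first inequality to $(Y^{i,x},Y^{i,x'})$ and the second to $(Y,Y^{i,x'})$. Summing over $i$ and using Jensen's inequality gives $|u^T\{\psi_\theta(x)-\psi_\theta(x')\}|^2\le u^T\Sigma_\theta u$. $\square$

**Theorem 3.3.** *Let $T_n$ be any estimators satisfying (2) with $\mu=\mu_n$. For every $\theta_0\in\Theta$,*

$$\lim_{K\to\infty}\ \liminf_{n\to\infty}\ \sup_{|\theta-\theta_0|\le Kr_n^{1/2}}\frac{E_\theta|T_n-\gamma(\theta)|^2}{R_n(\theta_0)}\ge1 .$$

**Proof.** Suppose not. A diagonal argument gives a number $\eta>0$ and a single subsequence along which, for every $K$, the supremum is eventually at most $1-\eta$. We may assume that $\lambda_n\to\lambda$ along it.

Fix $K$. Project $T_n$ onto a ball of radius $b=CKr_n^{1/2}$, centred at $\gamma(\theta_0)$, which contains all the relevant values of $\gamma(\theta)$. This preserves (2) and does not increase the loss. Take a smooth density supported in the unit ball and with finite Fisher information. Let $\pi$ be its rescaling to the ball $|\theta-\theta_0|\le Kr_n^{1/2}$, and let $r_na_n$ be the Bayes risk of the projected estimator under $\pi$. Eventually,

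$$a_n\le(1-\eta)\,v(\theta_0,\lambda_n)\le C. \tag{13}$$

Use the notation of Lemma 3.3, and put $\bar H=\int H_\theta(\psi_\theta)\pi(\theta)\,d\theta$. Integration by parts, as in the van Trees inequality (Gill and Levit, 1995), gives

$$\bar H-\int\Gamma\pi\,d\theta=-\int\{E_\theta T_n-\gamma(\theta)\}\nabla\pi(\theta)^T\,d\theta .$$

The Fisher information of $\pi$ is $C/(K^2r_n)$. By the Cauchy–Schwarz inequality and (13),

$$|\bar H-\Gamma(\theta_0)|\le C/K+o(1), \tag{14}$$

with $C$ independent of $K$.

Suppose first that $\lambda=0$, so that $nr_n\to1$. Then (11), (12), the continuity of $I$ and Jensen's inequality give

$$a_n\ge\{1-o(1)\}\operatorname{tr}\{\bar HI(\theta_0)^{-1}\bar H^T\}.$$

By (14) and Lemma 3.2, this contradicts (13) when $K$ is large.

Suppose now that $\lambda>0$. Then $\mu_n\to0$, $\kappa/\mu_n\to1$, and $n^2\mu_n^2r_n=1/\lambda_n$ is bounded. Hence $S(\psi_\theta)^2\le\operatorname{tr}\Sigma_\theta=O(K^2)$, uniformly on the support of $\pi$. Also $\kappa b^2=o(r_n)$. From (12) and (3),

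$$a_n\ge\int\left\{(1-\lambda_n)\operatorname{tr}J_{\theta_0}(\psi_\theta)+\lambda_n\operatorname{tr}\Sigma_\theta\right\}\pi(\theta)\,d\theta-o(1).$$

Let $\bar\psi=\int\psi_\theta\pi(\theta)\,d\theta$. By Jensen's inequality, $\int\Sigma_\theta\pi\,d\theta$ encloses $\bar\psi$, and $J_{\theta_0}(\bar\psi)\preceq\int J_{\theta_0}(\psi_\theta)\pi\,d\theta$. Therefore

$$a_n\ge\|\bar\psi\|^2_{\theta_0,\lambda_n}-o(1).$$

By (3), $H_{\theta_0}(\bar\psi)=\bar H+o(1)$. Inequalities (10) and (14) now give

$$a_n^{1/2}\ge v(\theta_0,\lambda_n)^{1/2}-C/K-o(1),$$

which again contradicts (13) when $K$ is large. $\square$

Since $v$ is continuous, Theorems 3.2 and 3.3 identify $R_n(\theta_0)$ as the local asymptotic minimax risk at every interior point of $\Theta_0$. The constant is the same under Gaussian and concentrated privacy. In particular, the Fisher bound is attainable in this sense if and only if $n\mu_n^2\to\infty$.

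For a scalar target under Gaussian privacy, the optimality extends to all symmetric monotone losses, with any finite number of nuisance parameters.

**Theorem 3.4.** *Let $k=1$, let $\ell:[0,\infty)\to[0,\infty)$ be nondecreasing, and let $T_n$ be $\mu_n$-GDP. For every $\theta_0\in\Theta$, with $\xi\sim N(0,1)$,*

$$\lim_{K\to\infty}\ \liminf_{n\to\infty}\ \sup_{|\theta-\theta_0|\le Kr_n^{1/2}}E_\theta\,\ell\left\{\frac{|T_n-\gamma(\theta)|}{R_n(\theta_0)^{1/2}}\right\}\ge E\,\ell(|\xi|).$$

*For bounded $\ell$ and $\theta_0$ interior to $\Theta_0$, the estimator of Theorem 3.2 attains equality.*

**Proof.** Attainment follows from Theorem 3.2 and the continuity of $v$. For the lower bound we may pass to subsequences, as in the previous proof. If $\mu_n$ is bounded away from zero, then $nR_n(\theta_0)\to v(\theta_0,0)$, and the claim is the classical local asymptotic minimax theorem (van der Vaart, 1998, Theorem 8.11). Assume therefore that $\mu_n\to0$.

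The map $a\mapsto\inf\{\|\psi\|_{\theta_0,\lambda_n}:H_{\theta_0}(\psi)=a\}$ is a norm on row vectors, bounded by $C|a|$. The Hahn–Banach theorem gives vectors $h_n$, with $|h_n|\le C$, such that

$$\Gamma(\theta_0)h_n=v(\theta_0,\lambda_n)^{1/2},\qquad |H_{\theta_0}(\psi)h_n|\le\|\psi\|_{\theta_0,\lambda_n}\quad\text{for all }\psi .$$

Put $\theta_t=\theta_0+tr_n^{1/2}h_n$, so that $\gamma(\theta_t)=\gamma(\theta_0)+\{t+o(1)\}R_n(\theta_0)^{1/2}$. We claim that, for fixed $t$ and $t'$,

$$D_n(P_{\theta_t},P_{\theta_{t'}})\le|t-t'|+o(1). \tag{15}$$

Take $\psi$ with $E_{\theta_0}\psi=0$ and $n\operatorname{var}_{\theta_t}\psi+(\operatorname{osc}\psi)^2/\mu_n^2\le1$. Put $e_t=p_{\theta_t}^{1/2}-p_{\theta_0}^{1/2}$, whose $L^2$ norm is $O(r_n^{1/2})$. The triangle inequality in $L^2$ gives

$$\operatorname{sd}_{\theta_0}\psi\le\operatorname{sd}_{\theta_t}\psi+O(r_n^{1/2})\operatorname{osc}\psi .$$

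Since $\operatorname{osc}\psi\le\mu_n$ and $nr_n\mu_n^2\to0$, it follows that $nr_n^{1/2}\|\psi\|_{\theta_0,\lambda_n}\le1+o(1)$. By differentiability in $L^2$,

$$E_{\theta_t}\psi=2\int\psi\,p_{\theta_0}^{1/2}e_t+\int\psi e_t^2=tr_n^{1/2}H_{\theta_0}(\psi)h_n+o(r_n^{1/2})\operatorname{sd}_{\theta_0}\psi+O(r_n\mu_n),$$

and the same holds for $t'$. The remainders are uniform in $\psi$. Now $\operatorname{sd}_{\theta_0}\psi\le\|\psi\|_{\theta_0,\lambda_n}$ and $nr_n\mu_n=\mu_n+(n\mu_n)^{-1}\to0$. This proves (15).

Fix $0\le a<a'$, and write $X_t=\{T_n-\gamma(\theta_t)\}/R_n(\theta_0)^{1/2}$. Consider the private test of $\theta_t$ against $\theta_{t+2a'}$ that rejects when $T_n>\gamma(\theta_0)+(t+a')R_n(\theta_0)^{1/2}$. Apply Theorem 3.1 on an arbitrarily fine finite grid of levels, and use (15) and the monotonicity of $\beta_n(\alpha)$ in $\alpha$. The two error probabilities then sum to at least

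$$\inf_\alpha\{\alpha+1-\Phi(z_\alpha+2a')\}-o(1)=2\Phi(-a')-o(1).$$

Consequently,

$$P_{\theta_t}(X_t>a)+P_{\theta_{t+2a'}}(X_{t+2a'}<-a)\ge2\Phi(-a')-o(1).$$

Integrate over $0\le t\le L-2a'$, apply Fatou's lemma and let $a'\downarrow a$. This gives

$$\liminf_n\frac1L\int_0^LP_{\theta_t}(|X_t|>a)\,dt\ge(1-2a/L)_+\,2\Phi(-a).$$

There is a measure $\nu$ such that $\ell(x)\ge\ell(0)+\int1\{x>a\}\,\nu(da)$, with equality outside a countable set. Integrate the last display with respect to $\nu$, using Fatou's lemma again. Taking $K=CL$ and letting $L\to\infty$ completes the proof. $\square$

**Example.** Let $d=1$ and $\gamma(\theta)=\theta$. The argument used for (5) gives

$$R_n(\theta)^{-1}=\sup_{l\le u}\left\{nE_\theta(2s_\theta\psi_{l,u}-\psi_{l,u}^2)-(u-l)^2/\mu_n^2\right\},$$

where $\psi_{l,u}$ is the score censored to $[l,u]$. This is the private analogue of $nI(\theta)$. At the other extreme, $\sup_\psi H_\theta(\psi)/\operatorname{osc}\psi=E_\theta|s_\theta|/2$. Hence, by Lemma 3.2, $R_n(\theta)\sim4/(n\mu_nE_\theta|s_\theta|)^2$ when $n\mu_n^2\to0$.

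## 4 Application to the multivariate normal mean

Let $y_i\sim N_d(\theta,\mathrm{Id})$ and $\gamma(\theta)=\theta$. The same calculation covers the mean vector of a balanced linear mixed model with known variance components, when privacy protects whole groups and the loss is the Mahalanobis distance. Let $\rho$ be the length of a standard normal vector in $\mathbb R^d$.

**Theorem 4.1.** *Let $b$ be the unique positive solution of $E(\rho-b)_+=4db/(n\mu^2)$. Then*

$$R_n(\theta)=\frac{d^2}{n\,E\{\rho\min(\rho,b)\}},$$

*and the infimum in (9) is attained by a multiple of $(x-\theta)\min\{1,b/|x-\theta|\}$.*

**Proof.** By translation we may take $\theta=0$. Average $O^T\psi(Ox)$ over the orthogonal group. This preserves the constraint and, by convexity, does not increase the objective in (9). The average has the form $f(|x|)x/|x|$.

Comparing $x$ with $-x$ shows that every enclosing matrix dominates $4(\sup f^2)\,\mathrm{Id}$, and this matrix does enclose the function. Thus $S^2=4d\sup f^2$. Also $\operatorname{tr}J=Ef(\rho)^2$, and the constraint reads $E\{\rho f(\rho)\}=d$. With $\tau=4d/(n\mu^2)$, homogeneity gives

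$$\frac{d^2}{nR_n}=\sup_f\left[2E\{\rho f(\rho)\}-Ef(\rho)^2-\tau\sup f^2\right].$$

Under the restriction $\sup|f|\le b$, the first two terms are maximised pointwise by $f(\rho)=\min(\rho,b)$. The resulting function of $b$ has the strictly decreasing derivative $2E(\rho-b)_+-2\tau b$. At its zero, $\tau b^2=E[f(\rho)\{\rho-f(\rho)\}]$, so the maximum equals $E\{\rho f(\rho)\}$. $\square$

For $d=1$ the result is

$$R_n=\frac1{n\{2\Phi(b)-1\}},\qquad \frac{2\phi(b)}b-2\Phi(-b)=\frac4{n\mu^2}.$$

The second equation defines the minimax tuning constant of Huber (1964) at contamination level $4/(4+n\mu^2)$. The customary value $b=1.345$ is thus optimal for $n\mu^2\approx65$, where the risk is about $1.22/n$. As $n\mu^2\to0$, we have $R_n\sim2\pi/(n\mu)^2$.

If $d\to\infty$ in the formula with $\tau$ fixed, then $\rho/d^{1/2}\to1$, and so $R_n\sim d/n+4d^2/(n\mu)^2$. This recovers the known form of the rate (Cai et al., 2021), now with explicit constants.

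## 5 Discussion

A bounded estimating function with Gaussian noise is first-order optimal among all procedures satisfying Gaussian differential privacy. This holds for tests of simple hypotheses as $\mu\to0$, and for estimation in regular models whenever $n\mu\to\infty$. The optimal estimating functions are of the type studied in robust statistics, with the privacy level determining the tuning constant.

The releases in Algorithm 1 also suit Bayesian analysis. An ABC algorithm whose kernel is the density of the added noise targets the exact posterior given the release (Fearnhead and Prangle, 2012; Wilkinson, 2013; Gong, 2022).

Some questions remain open. Theorem 3.3 also applies under pure differential privacy, but Algorithm 1 does not satisfy that requirement. We have not determined the optimal constant there, or under $(\epsilon,\delta)$-privacy. The estimation results keep $d$ fixed and give no rate for the remainder. Finally, (9) is a convex problem, but we have not studied the cost of solving it in a general model.

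## Appendix: Construction details

*Construction for (A1).* For each $\theta\in\Theta_0$, take the function $\zeta_\theta$ from the proof of Lemma 3.2. On some open ball around $\theta$, its sensitivity matrix is within $1/2$ of the identity. For $\theta',\theta''$ in this ball,

$$|E_{\theta'}\zeta_\theta-E_{\theta''}\zeta_\theta|\ge|\theta'-\theta''|/2 .$$

Choose a finite subcover of $\Theta_0$, with Lebesgue number $\delta_0$. The pairs of points of $\Theta_0$ at distance at least $\delta_0$ form a compact set. By identifiability, each such pair is separated by the expectation of an indicator function. By continuity, the separation stays bounded away from zero on a neighbourhood of the pair. Choose a finite subcover again, and stack all the selected functions into $\zeta$.

*Construction for (A2).* For each $(\theta',\lambda')\in\Theta_0\times[0,1]$, choose $\psi$ with $H_{\theta'}(\psi)=\Gamma(\theta')$ and $\|\psi\|^2_{\theta',\lambda'}<(1+\varepsilon)v(\theta',\lambda')$. By (3) and Lemma 3.2, both inequalities in (A2) hold on a set

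$$\{(\theta,\lambda):|\theta-\theta'|<2\delta',\ |\lambda-\lambda'|<2\delta'\}$$

contained in $\Theta\times[0,1]$. Cover $\Theta_0\times[0,1]$ by finitely many of the corresponding sets of radius $\delta'$. Let $j(\tilde\theta,\lambda)$ be the index of the first one containing $(\tilde\theta,\lambda)$, and let $\delta$ be the smallest of their radii.
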